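# Dual canonical bases for iquantum groups of every finite Satake type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a dual canonical basis for the universal iquantum group of an arbitrary Satake diagram of finite type. The relative braid group permutes this basis, and its structure constants are positive in every simply-laced type. The construction realizes the iquantum group through the iHopf algebra of a quantum parabolic subgroup, and derives the basis from Lusztig's canonical basis of the modified quantum group. We also prove the conjecture of Berenstein and Greenstein that, up to sign, the quantum Casimir elements belong to the double canonical basis.

## 1. Introduction

### 1.1. What was known

Qin [Q] constructed a basis with positive structure constants for the Drinfeld double quantum group of type ADE. Berenstein and Greenstein [BG] constructed a double canonical basis in every type. Lu and Wang [LW] extended Qin's construction to the quasi-split iquantum groups of type ADE other than AIII$_{2r}$. Lu and Pan [LP] proved that these bases are braid invariant, and identified Qin's basis with that of [BG].

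The strongest result so far is due to Chen, Lu, Pan, Ruan and Wang. Using the iHopf algebras of [I], they constructed in [II] a braid invariant dual canonical basis for every *quasi-split* iquantum group of finite type. For the double, it is the basis of [BG].

For Satake diagrams with black nodes there are relative braid symmetries [WZ] and integral forms with PBW bases [SZ]. To my knowledge, no dual canonical basis was known. The introductions of [LP] and [II] pose the problem of constructing one in all types. The paper [II] also asks whether dual canonical bases have any direct connection with Lusztig's basis $\dot{\mathbf B}$ of the modified quantum group. We answer both questions in finite type.

### 1.2. Results

Let $\mathfrak g$ be semisimple, with Dynkin diagram $I$ and weight lattice $P$, and put $\mathfrak h=\mathbb Q\otimes P$. For $M\subset I$, let $\mathfrak h_M$ be the span of the $\alpha_m$ with $m\in M$, and let $w_M$ be the longest element of $W_M$. Define $\tau_M$ by $w_M\alpha_m=-\alpha_{\tau_Mm}$. Let $\mathrm{ht}_M(\mu)$ be the sum of the coefficients in $\mu$ of the simple roots *outside* $M$.

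Let $\mathcal A=\mathbb Z[v^s:s\in\mathbb Q]$, with fraction field $\Bbbk$. Let $\mathfrak m$ be the $\mathbb Z$-span of the $v^s$ with $s<0$.

Let $\mathbb U$ be the Drinfeld double of [I, §3.1] over $\Bbbk$, with Cartan elements $K_\mu,K'_\mu$ for all $\mu\in\mathfrak h$. Thus $[E_i,F_j]=\delta_{ij}(v_i^{-1}-v_i)(K_i-K_i')$. The bar anti-involution inverts $v$ and fixes the generators. Let $\widetilde T_i$ be the normalized braid operators of [I], and let $\mathbf C$ be the dual canonical basis of $\mathbb U$. For $\gamma=K_\mu K'_\nu$ put $\gamma\diamond u=\gamma^{1/2}u\gamma^{1/2}$.

Fix a Satake diagram $(I,J,\tau)$, where $J$ is the set of black nodes. So $\tau|_J=\tau_J$. We allow $J=I$. Put $\theta=w_J\tau$ and
$$\Gamma=\{K_\mu K'_\nu:\nu-\tau\mu\in\mathfrak h_J\},\qquad G_i=K'_i\diamond\widetilde T_{w_J}(E_{\tau i}),\qquad B_i=F_i+G_i\quad(i\notin J).$$
For $j\in J$ put $B_j=F_j$. The universal iquantum group $\mathbb U^\imath$ is generated by $\Gamma$, the $E_j$ with $j\in J$, and all the $B_i$.

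Let $\mathbb P=\mathbb U_J^+\,\Gamma\,\mathbb U^-$. Let $\Lambda:\mathbb U\to\mathbb P$ be the projection defined by $\mathbb U=\bigoplus_{\alpha,\mu,\nu}\mathbb U^+_\alpha K_\mu K'_\nu\mathbb U^-$.

**Theorem A.**

1. For each $b\in\mathbf C\cap\mathbb P$ there is a unique bar invariant $C_b\in\mathbb U^\imath$ with $\Lambda(C_b)\in b+\mathfrak m\mathbf C$. These elements form a basis $\mathbf C^\imath$ of $\mathbb U^\imath$, with structure constants in $\mathcal A$. For $J=\emptyset$ it is the basis of [II].
2. The basis $\mathbf C^\imath$ is permuted by the relative braid operators $\mathbf T_i$ ($i\notin J$), by the operators $\widetilde T_j$ ($j\in J$), and by the anti-involution $\sigma^\imath$.
3. If $\mathfrak g$ is simply laced, the structure constants have nonnegative coefficients.

Part 3 is new even for the quasi-split type AIII$_{2r}$. The fractional exponents are only a convenience: $\mathbf C^\imath$ restricts to a basis of the usual algebra $\widetilde{\mathbf U}^\imath$ over $\mathbb Q(v^{1/2})$, with structure constants in $\mathbb Z[v^{\pm1/2}]$.

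Let $\mathcal O$ be the quantum coordinate ring of the simply connected group, and let $\mathbf B^*$ be its basis dual to $\dot{\mathbf B}$. Let $\mathcal O_J$ be the quantum coordinate ring of the parabolic subgroup of type $J$. Give both the $\tau$-twisted iHopf product $*$ of [I].

**Theorem B.** The algebra $(\mathcal O,*)$ has a basis $\{L_g\}_{g\in\mathbf B^*}$, obtained from $\mathbf B^*$ and the quasi-R-matrix by Lusztig's lemma. The nonzero images of the $L_g$ form a basis $\mathbf L_J$ of $\mathcal O_J$. There is an algebra embedding $\Xi:(\mathcal O_J,*)\to\mathbb U^\imath$ such that
$$\mathbf C^\imath=\Gamma\diamond\Xi(\mathbf L_J).$$

So one basis, indexed by $\dot{\mathbf B}$, gives the dual canonical bases of all Satake diagrams with a given $\tau$. The case $J=I$ gives $\mathbf C$ itself. We do not address the analogous question in [II] about the modified *iquantum* group.

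For a finite-dimensional simple module $V$, let $Z_V$ be its quantum Casimir element. This is the central element of $\mathbb U$ whose Cartan term in $\mathbb U^+\otimes\mathbb U^0\otimes\mathbb U^-$ is
$$\sum_\nu\dim V_\nu\;v^{(2\rho,\nu)}K_{-\nu}K'_\nu .$$

**Theorem C.** If $V$ has highest weight $\lambda$, then $(-1)^{\langle2\rho^\vee,\lambda\rangle}Z_V\in\mathbf C$.

This is [BG, Conjecture 1.26], proved there for $\mathfrak{sl}_2$. The normalization in [BG] differs by central Cartan monomials, which permute $\mathbf C$.

Several ideas come from earlier work. The map $\Lambda$ is a version of the Letzter map, and its factorization through a Heisenberg double is due to Kolb and Yakimov [KY1, KY2]. Maps from twisted coordinate rings to quantum groups and coideal subalgebras go back to [JL, KS]. Lemma 4.1 reflects the relation between string and Lusztig parameters; compare [BZ].

## 2. Conventions and quoted results

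In a space with a distinguished basis, $x\equiv y$ means that $x-y$ is an $\mathfrak m$-combination of basis elements. Two bases are *equivalent* if they have the same $(\mathbb Z+\mathfrak m)$-span and $\equiv$ is a bijection between them. We write $|x|$ for the weight of $x$.

### 2.1. The coordinate ring

Let $U$ be the quantum group over $\Bbbk$ with Lusztig's generators $e_i,f_i$, and with elements $h_\mu$ ($\mu\in\mathfrak h$) acting in weight $\nu$ by $v^{(\mu,\nu)}$. We use the coproduct
$$\Delta(x)=x\otimes h_{-\alpha_i/2}+h_{\alpha_i/2}\otimes x\qquad(x=e_i,f_i).$$
The antipode satisfies $\mathsf s(e_i)=-v_i^{-1}e_i$ and $\mathsf s(f_i)=-v_if_i$. Lusztig's bar involution reverses $\Delta$. The anti-automorphism $u\mapsto u^{\mathsf t}$ that exchanges $e_i,f_i$ and fixes $h_\mu$ preserves $\Delta$.

Let $\kappa$ act in weight $(\mu,\nu)$ by $v^{(\mu,\nu)}$. Then $\Delta_L=\kappa^{1/2}\Delta\kappa^{-1/2}$ is Lusztig's coproduct. His quasi-R-matrix $\Theta$ satisfies $\bar\Theta=\Theta^{-1}$, and is integral in finite type [L1, 4.1, 24.1]. The R-matrix $R=\kappa^{1/2}\bar\Theta\kappa^{1/2}$ satisfies
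$$R\Delta=\Delta^{op}R,\quad\bar R=R^{-1}=(\mathsf s\otimes1)R,\quad(\Delta\otimes1)R=R_{13}R_{23},\quad(1\otimes\Delta)R=R_{13}R_{12}.$$

Let $\mathcal O$ be the Hopf algebra of matrix coefficients of finite-dimensional weight modules. Put
$$(x\rhd g\lhd y)(u)=g(yux),\qquad\bar g(u)=\overline{g(\bar u)}.$$
Then $g\mapsto\bar g$ reverses products. A weight element $g$ has left and right weights $l(g),r(g)$, defined by $g(u)=g(1_{l(g)}u1_{r(g)})$. The quotient $\mathcal O_J$ consists of the restrictions to the subalgebra generated by all $e_i,h_\mu$ and the $f_j$ with $j\in J$.

We use the following facts [L1, Chapters 25–29; Ka1; Ka3].

* The basis $\mathbf B^*$ is bar invariant and has structure constants in $\mathcal A$.
* It is an upper global basis for $\rhd$, and $\mathcal O$ is a union of finite-dimensional sub-bimodules spanned by subsets of $\mathbf B^*$.
* Restriction to $\mathcal O_J$ kills a subset of $\mathbf B^*$ and maps the rest bijectively onto a basis $\mathbf B_J^*$.

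For the last fact, recall that the element of $\dot{\mathbf B}$ labelled by $(b,b',\zeta)$ is $b^+b'^-1_\zeta$ plus terms $x^+y^-1_\zeta$ with $|y|<|b'|$. So the elements with $b'$ supported on $J$ span the modified parabolic subalgebra.

### 2.2. The Borel algebra

The elements $\vartheta_i=(v_i-v_i^{-1})e_ih_{\alpha_i/2}$ generate a subalgebra $\mathbf f$. Together with the $h_\mu$ they generate the Borel Hopf algebra $\mathbb B$ of [I]. It has the nondegenerate symmetric Hopf pairing
$$\varphi(\vartheta_i,\vartheta_j)=\delta_{ij}(v_i-v_i^{-1}),\qquad\varphi(h_\mu,h_\nu)=v^{(\mu,\nu)},\qquad\varphi(\vartheta_i,h_\mu)=0.$$
We regard $a\in\mathbb B$ as the function $\varphi(a,\cdot)$. For $x\in\mathbf f$ we then have $r(xh_\nu)=\nu$ and $l(xh_\nu)=|x|+\nu$. Restriction of functions is a Hopf map $\ell:\mathcal O_J\to\mathbb B$.

Let $\mathbf D$ be the basis of $\mathbb B$ dual to the elements $b1_\nu$, with $b$ in the canonical basis of $U^+$. It contains $\vartheta_i$ and $h_\nu$. By bar invariance, it consists of the elements $h_{\nu/2}\,c\,h_{\nu/2}$, with $c$ in the normalized dual canonical basis of $\mathbf f$.

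Put $\Omega=(\mathsf t\otimes1)R=\sum\Omega'\otimes\Omega''$. Then $\varphi(a,b)=(a\otimes b)(\Omega)$, because both sides are bialgebra pairings that agree on generators. In particular $\Omega$ and $\Omega^\tau=(\tau\otimes1)\Omega$ are symmetric. The iHopf product on $\mathcal O_J$ is
$$g*g'=\sum(g\lhd\tau\Omega')(\Omega''\rhd g').\tag{2.1}$$

Let $T_j$ be Lusztig's operator $T'_{j,-1}$ on modules. For a reduced word $w_M=s_{j_N}\cdots s_{j_1}$ and $\mathbf a\in\mathbb N^N$, define $e^{\mathbf a}$ by
$$T_{w_M}e^{\mathbf a}=T_{j_N}e_{j_N}^{(a_N)}\cdots T_{j_1}e_{j_1}^{(a_1)}.\tag{2.2}$$
These are the PBW monomials $\cdots T_{j_1}^{-1}(e_{j_2}^{(a_2)})\,e_{j_1}^{(a_1)}$. They form a basis of $U_M^+$ equivalent to the canonical basis [S, L2].

Let $\mathbb B_M$ be generated by all $h_\mu$ and the $\vartheta_m$ with $m\in M$. Its basis $\{D_{\mathbf a,\nu}\}$ dual to $\{e^{\mathbf a}1_\nu\}$ is equivalent to $\mathbf D\cap\mathbb B_M$. Let
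$$X_M=\{x\in\mathbf f:e_m\rhd x=0\text{ for all }m\in M\}.$$
This is the algebra of right coinvariants of the projection $\mathbb B\to\mathbb B_M$. It is spanned by $\mathbf D\cap X_M$.

**Lemma 2.1** (cf. [Ki]). *The elements $v^{(|x|,l(b))/2}xb$, with $x\in\mathbf D\cap X_M$ and $b\in\mathbf D\cap\mathbb B_M$, form a basis equivalent to $\mathbf D$.*

*Proof.* Extend the sequence $(j_1,\dots,j_N)$ to one for $w_I$. The PBW monomials are then $ye^{\mathbf a}$ with $y\in U^+\cap T_{w_M}^{-1}(U^+)$. The only term of $\Delta_L(y)$ with second factor in $U_M^+$ is $y\otimes1$ [L1, 38.1.6]. So for $x\in X_M$ and $b\in\mathbb B_M$,
$$v^{(|x|,l(b))/2}(xb)(ye^{\mathbf a})=(x\otimes b)\big(\Delta_L(ye^{\mathbf a})\big)=x(y)\,b(e^{\mathbf a}).$$
Thus the normalized product takes the two dual PBW bases to the dual PBW basis of $\mathbb B$. ∎

### 2.3. The double

By [I, §§2.2, 2.3, 4.1], we may identify $\mathbb U$ with $\mathbb B\otimes\mathbb B$, with the product
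$$(a\otimes b)(a'\otimes b')=\sum(a\lhd\Omega')(\tilde\Omega'\rhd a')\otimes(b\lhd\tilde\Omega'')(\Omega''\rhd b').\tag{2.3}$$
Here $\tilde\Omega$ is a second copy of $\Omega$. Put $a^+=a\otimes1$ and $b^-=1\otimes b$. Then $E_i=\vartheta_i^+$, $F_i=\vartheta_i^-$, $K_\mu=h_\mu^+$ and $K'_\mu=h_\mu^-$. Moreover
$$a^+b^-=\sum(a\lhd\Omega')\otimes(\Omega''\rhd b),\qquad a\otimes b=\sum(a\lhd\Omega')^+(\mathsf s^{-1}\Omega''\rhd b)^-,\tag{2.4}$$
$$\Delta(a\otimes b)=\sum(a_{(1)}\otimes b_{(2)})\otimes a_{(2)}^+b_{(1)}^-.\tag{2.5}$$
Besides its weight grading, $\mathbb U$ has the grading $\deg(a\otimes b)=r(a)+l(b)$. Put
$$\langle a\otimes b\rangle=v^{\frac12(l(a),r(b))+\frac12(r(a),l(b))}\,a\otimes b .$$
The *standard basis* consists of the $\langle a\otimes b\rangle$ with $a,b\in\mathbf D$. The operator $K_\mu K'_\nu\diamond$ permutes it, adding $(\mu,\nu)$ to $(r(a),r(b))$.

The anti-involution $\sigma$ fixes $E_i,F_i$ and exchanges $K_\mu,K_\mu'$. The involution $\omega$ exchanges $E_i,F_i$ and also $K_\mu,K'_\mu$. The $\widetilde T_i$ commute with bar and $\omega$, and act on both gradings by $s_i$. They satisfy
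$$\sigma\widetilde T_i\sigma=\widetilde T_i^{-1},\qquad\widetilde T_i(E_i)=K_i'^{-1}\diamond F_i,\qquad X_M^\pm=\mathbb U^\pm\cap\widetilde T_{w_M}(\mathbb U^\pm).$$
For the last identity see [L1, 38.1.6] and [Ki]. We quote two results.

**(D1)** [II, Theorems B–D] The basis $\mathbf C$ is obtained from the standard basis by Lusztig's lemma, so the two are equivalent. It is permuted by $\diamond$, $\widetilde T_i$, $\sigma$, $\omega$ and $\tau$.

**(D2)** [Q; LP; II] In type ADE, the structure constants of $\mathbf C$ have nonnegative coefficients.

Since $\mathbb P$ is bar stable and spanned by standard elements, $\mathbf C\cap\mathbb P$ is a basis of $\mathbb P$.

### 2.4. The iquantum group

Put $\mathcal E_i=v_i^{1/2}E_i/(v_i-v_i^{-1})$ and $\mathcal F_i=v_i^{-1/2}F_i/(v_i^{-1}-v_i)$. In these generators $\widetilde T_i$ is Lusztig's $T''_{i,1}$, and for $i\notin J$ the element $B_i$ is proportional to
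$$\mathcal F_i-v^{-(\alpha_i,\alpha_i+\theta\alpha_i)/2}\,\widetilde T_{w_J}(\mathcal E_{\tau i})K'_i.$$
The coefficient is the distinguished parameter of [WZ]. So our algebra is the image of theirs under their rescaling automorphism, with $\Gamma$ enlarged. Their results take the following form.

**(I1)** [Ko, Proposition 6.2; WZ, Proposition 2.6] The algebra $\mathbb U^\imath$ is a right coideal of $\mathbb U$. If monomials $F_{i_1}\cdots F_{i_n}$ form a basis of $\mathbb U^-$, the corresponding $B_{i_1}\cdots B_{i_n}$ form a basis of $\mathbb U^\imath$ over $\mathbb U_J^+\Gamma$.

**(I2)** [WZ, Theorem A] There is a unique formal series $\Upsilon$ in $\mathbb U^+$ with constant term $1$ that commutes with $\Gamma$ and $E_j,F_j$ ($j\in J$) and satisfies $B_i\Upsilon=\Upsilon\sigma(B_i)$. The anti-involution $\sigma^\imath$ fixes $B_i,E_j$, equals $\sigma$ on $\Gamma$, and satisfies $\sigma^\imath(u)\Upsilon=\Upsilon\sigma(u)$.

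For $\tau$-stable $M\supset J$, the part $\Upsilon_M$ of $\Upsilon$ on which $\mathrm{ht}_M$ vanishes is therefore the series of the subdiagram $M$. In particular $\Upsilon_J=1$.

**(I3)** [WZ, Theorems B, C, G] The $\widetilde T_j$ with $j\in J$ preserve $\mathbb U^\imath$. For $i\notin J$ and $M=J\cup\{i,\tau i\}$ we have $\tau_MJ=J$. With $r_i=w_Mw_J=w_Jw_M$, the automorphism $\mathbf T_i$ of $\mathbb U^\imath$ satisfies
$$\mathbf T_i^{-1}(u)\,\Upsilon_M=\Upsilon_M\,\widetilde T_{r_i}^{-1}(u).$$

Grade $\mathbb U$ by $\mathrm{ht}_J$ of the weight. The lowest component of $B_{i_1}\cdots B_{i_n}$ is $F_{i_1}\cdots F_{i_n}$. So (I1) gives:

**(L)** The map $\Lambda:\mathbb U^\imath\to\mathbb P$ is bijective, and $u\in\mathbb U^\imath$ has the same lowest component as $\Lambda u$.

## 3. The basis of $\mathcal O_J$

Let $U\otimes U$ act on $\mathcal O$ by $(x\otimes y)g=y\rhd g\lhd\tau(x^{\mathsf t})$. Put
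$$\langle g\rangle=\kappa^{1/2}g=v^{(\tau l(g),r(g))/2}g,\qquad\psi(g)=R\bar g .$$

**Proposition 3.1.** *The map $\psi$ is an anti-involution of $(\mathcal O_J,*)$. For $g\in\mathbf B_J^*$ there is a unique $\psi$-invariant $L_g\in\langle g\rangle+\mathfrak m\langle\mathbf B_J^*\rangle$. These elements form a basis $\mathbf L_J$ with structure constants in $\mathcal A$. Restriction $\mathcal O\to\mathcal O_J$ sends $L_g$ to $L_g$ if $g$ survives, and to $0$ otherwise.*

*Proof.* The element $R$ acts through $\Omega^\tau$, so $\psi$ descends to $\mathcal O_J$. Since $\bar R=R^{-1}$, we have $\psi^2=1$.

Let $m$ be the ordinary product. Let legs $1,2$ act on the first factor of $\mathcal O\otimes\mathcal O$, and legs $3,4$ on the second. Then
$$g*g'=m\,R_{14}(g\otimes g'),\qquad\overline{g*g'}=m\,R_{32}^{-1}(\bar g'\otimes\bar g),\qquad R\,m=m\,R_{14}R_{12}R_{34}R_{32}.$$
Hence $\psi(g*g')=\psi(g')*\psi(g)$.

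We also have
$$\psi\langle g\rangle=\langle\bar\Theta\bar g\rangle.\tag{3.1}$$
The operator $\bar\Theta-1$ is integral and strictly raises $r(g)$. Apply Lusztig's lemma [L1, 24.2.1] in the finite-dimensional sub-bimodules spanned by subsets of $\mathbf B^*$, and in their images in $\mathcal O_J$. This gives $L_g$. Uniqueness gives the assertion about restriction. Integrality of the structure constants follows from (2.1) and the integrality of $\Theta$. ∎

Each $L_g$ is homogeneous for $l+\tau r$, because $\psi$ preserves this grading.

## 4. The half twist

Put $T=T_{w_J}$, and define $e^{\mathbf a}$ by (2.2) with $M=J$. Let $U_J$ be generated by $e_j,f_j$ ($j\in J$) and $h_\mu$ ($\mu\in\mathfrak h_J$).

**Lemma 4.1.** *Let $\mathbf X$ be an upper global basis of a finite-dimensional $U_J$-module. For $x\in\mathbf X$, let $x_\downarrow$ be the lowest element of its crystal component. There is $\mathbf a(x)\in\mathbb N^N$ such that*
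$$Te^{\mathbf a}x\equiv\delta_{\mathbf a,\mathbf a(x)}\,x_\downarrow\qquad\text{for all }\mathbf a.$$
*The map $x\mapsto(\mathbf a(x),x_\downarrow)$ is injective.*

*Proof.* Fix $j\in J$. The upper crystal lattice at $v=\infty$ is a direct sum of strings
$$u_k={n\brack k}_{v_j}^{-1}f_j^{(k)}u_0\qquad(0\le k\le n),$$
whose members reduce to the elements of $\mathbf X$. Put $m=k-a$. If $m<0$, then $e_j^{(a)}u_k=0$. Otherwise [L1, 5.2.2] gives
$$T_je_j^{(a)}u_k=(-1)^mv_j^{-m(n-m+1)}{k\brack m}_{v_j}u_{n-m}.$$
The coefficient is $1$ for $m=0$. For $m>0$ it has degree $-m(n-k+1)<0$ in $v_j$.

The matrix of $T_je_j^{(a)}$ in the basis $\mathbf X$ is integral. Therefore
$$T_je_j^{(a)}x\equiv\delta_{a,\varepsilon_j(x)}\,\tilde f_j^{\max}x .$$
The pair $(\varepsilon_j(x),\tilde f_j^{\max}x)$ determines $x$. Now iterate using (2.2), and recall that $\tilde f_{j_N}^{\max}\cdots\tilde f_{j_1}^{\max}x=x_\downarrow$ [Ka2]. ∎

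Define $t$ by $t1_\nu=v^{(\nu,\theta\nu)/2}\,T1_\nu$. Let $\Omega_0$ be the part of $\Omega$ in which $\mathrm{ht}_J|\Omega'|=0$.

**Lemma 4.2.** *We have $\Delta(t)=(t\otimes1)\,\Omega_0^\tau\,(1\otimes t)$.*

*Proof.* Factor $\kappa=\kappa_J\kappa_\perp$ along $\mathfrak h=\mathfrak h_J\oplus\mathfrak h_J^\perp$. The map $\theta$ is $-1$ on the first summand and $\tau$ on the second. Let $\Theta_J$ and $R_J$ be the quasi-R-matrix and R-matrix of $U_J$.

The standard identity $\Delta_L(T)=\Theta_J(T\otimes T)$ [L1, 5.3.4; BK, §3] gives
$$\Delta(t)=R_J^{-1}\kappa_\perp^\tau\,(t\otimes t),\qquad\kappa_\perp^\tau=(\tau\otimes1)\kappa_\perp .$$
From $T_j(e_j)=-h_{-\alpha_j}f_j$ and $T_j(f_j)=-e_jh_{\alpha_j}$ we obtain
$$te_jt^{-1}=-v_jf_{\tau j},\qquad tf_jt^{-1}=-v_j^{-1}e_{\tau j}\qquad(j\in J).\tag{4.1}$$
Thus $t\,\tau(u^{\mathsf t})\,t^{-1}=\mathsf s(u)$ for $u\in U_J$. Applying this to the first leg of $R_J$ gives
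$$(t\otimes1)\,\Omega_0^\tau=R_J^{-1}\kappa_\perp^\tau\,(t\otimes1),\tag{4.2}$$
and the lemma follows. ∎

## 5. Construction of the basis

### 5.1. A degeneration of the double

Let $M\supset J$ be $\tau$-stable. The *type* of a pair of weight elements $a,b\in\mathbb B$ is
$$(p,d,q)=\big(\mathrm{ht}_M(l(a)-r(a)),\ \mathrm{ht}_M(r(b)-l(a)),\ \mathrm{ht}_M(l(b)-r(b))\big).$$
Let $\mathbb U(p,d,q)$ be the span of the products $a^+b^-$ of this type. Then $\mathbb U$ is the direct sum of these spaces. We use the following notation:

* $\mathbb U^{\ge m}$ is the sum of the spaces with $d\ge m$;
* $\mathbb U[n]$ is the sum of the spaces with $p+d+q=n$;
* $\Lambda_M$ is the projection onto the sum of the spaces with $p=d=0$.

In (2.3) and (2.4), a term in which $\Omega'$ has height $s$ shifts the type by $(-s,2s,-s)$. The factor $\tilde\Omega$ does not change $d$. Hence $\mathbb U^{\ge m}$, $\mathbb U[n]$ and $\Lambda_M|_{\mathbb U^{\ge0}}$ are unchanged if we define them using $a\otimes b$ in place of $a^+b^-$. It also follows that the $\mathbb U^{\ge m}$ form an algebra filtration.

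The generators of $\mathbb U^\imath$ have $d=0$, so $\mathbb U^\imath\subset\mathbb U^{\ge0}$. Note also that $\Lambda=\Lambda\Lambda_M$.

For the rest of §5 take $M=J$. The associated graded algebra $\mathbb H$ is $\mathbb B\otimes\mathbb B$ with the product (2.3), in which $\Omega$ is replaced by $\Omega_0$ and $\tilde\Omega$ is kept. Taking the component with $d=0$ is an algebra map $\pi:\mathbb U^{\ge0}\to\mathbb H$.

The algebra $\mathbb P$ is spanned by the $a\otimes b$ with $a\in\mathbb B_J$ and $r(b)-\tau r(a)\in\mathfrak h_J$. It is also a subalgebra of $\mathbb H$. Write $\Lambda$ for the coordinate projection $\mathbb H\to\mathbb P$ as well. Then $\Lambda=\Lambda\pi$ on $\mathbb U^{\ge0}$.

### 5.2. The map $\xi$

Define $\xi:\mathcal O_J\to\mathbb H$ by
$$\xi(g)(x\otimes y)=g\big(y\,t\,\tau(x)\big).$$
It is an algebra map for $*$. Indeed, by (2.1), (2.3) and Lemma 4.2, both $\xi(g*g')$ and $\xi(g)\xi(g')$ take at $x\otimes y$ the value
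$$\sum g\big(\tilde\Omega''y_{(1)}\,t\,\tau(\Omega_0'x_{(1)})\big)\;g'\big(y_{(2)}\Omega_0''\,t\,\tau(x_{(2)}\tilde\Omega')\big).$$

Let $x$ and $y$ run through weight bases of $U^+$, and let stars denote dual bases. The scalar in the definition of $t$ is absorbed by the normalizations, and we get the finite sum
$$\xi\langle g\rangle=\sum_{x,y,\nu}g(y\,T\,x1_\nu)\,\big\langle\tau(x1_\nu)^*\otimes(y1_{\nu'})^*\big\rangle,\qquad\nu'=w_J(\nu+|x|).\tag{5.1}$$
The terms with $p=0$ are those with $x\in U_J^+$. They are exactly the terms in $\mathbb P$.

**Lemma 5.1.** *There is an injection $\beta:\mathbf B_J^*\to\mathbf C\cap\mathbb P$ such that $\Lambda\xi\langle g\rangle\equiv\beta(g)$. Moreover $\Gamma\diamond\beta(\mathbf B_J^*)=\mathbf C\cap\mathbb P$. In particular, $\Lambda\xi$ is injective.*

*Proof.* Apply Lemma 4.1 to $\mathcal O_J$ with the action $\rhd$. By (5.1),
$$\Lambda\xi\langle g\rangle=\sum_{\mathbf a}\big\langle\tau D_{\mathbf a,r(g)}\otimes\ell(Te^{\mathbf a}\rhd g)\big\rangle\equiv\big\langle\tau D_{\mathbf a(g),r(g)}\otimes\ell(g_\downarrow)\big\rangle .$$
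The nonzero function $g_\downarrow$ is killed by $f_j\rhd$ for all $j\in J$. By the triangular decomposition, it is determined by its restriction to $\mathbb B$. So $\ell(g_\downarrow)$ is nonzero, lies in $\mathbf D$, and determines $g_\downarrow$. This proves the first assertion.

The $\Gamma$-orbits on $\mathbf C\cap\mathbb P$ are indexed by pairs $(\mathbf a,b)$, with $b$ in the canonical basis of $U^+$. Fix such a pair and take $\lambda$ sufficiently dominant. The element $g_0\in\mathbf B^*_J$ dual to $b1_{-\lambda}$ is a matrix coefficient at the lowest vector of the simple module of lowest weight $-\lambda$. So it is lowest in its $J$-crystal component.

That component has exactly $\dim(U^+_J)_{|e^{\mathbf a}|}$ elements $g$ of right weight $-w_J\lambda-|e^{\mathbf a}|$. Their monomials $e^{\mathbf a(g)}$ are distinct and have weight $|e^{\mathbf a}|$. By counting, one of them is $e^{\mathbf a}$. ∎

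For dominant $\lambda$, let $\eta_\lambda$ be the lowest vector of the simple module of lowest weight $-\lambda$. Then $\eta'_\lambda=T^{-1}\eta_\lambda$ is the highest canonical basis vector of $U_J\eta_\lambda$. For an extremal vector $\eta$, let $c(\eta,\eta')(u)$ be the coefficient of $\eta$ in $u\eta'$. For $i\in I$ and $j\in J$ put
$$c_\lambda=c(\eta_\lambda,\eta'_\lambda),\qquad g_i=c(e_i\eta_{\varpi_i},\eta'_{\varpi_i}),\qquad g_j'=c(\eta_{\varpi_j},f_{\tau j}\eta'_{\varpi_j}),$$
where the $\varpi_i$ are the fundamental weights. Put $\gamma_\lambda=K_{-\theta\lambda}K'_{-\lambda}\in\Gamma$.

**Lemma 5.2.** *The elements $\langle c_\lambda\rangle,\langle g_i\rangle,\langle g'_j\rangle$ of $\mathcal O_J$ are $\psi$-invariant, and*
$$\xi\langle c_\lambda\rangle=\gamma_\lambda,\qquad\xi\langle g_i\rangle=\gamma_{\varpi_i}\diamond B_i,\qquad\xi\langle g'_j\rangle=(\gamma_{\varpi_j}K_j^{-1})\diamond E_j .$$

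*Proof.* These matrix coefficients are bar invariant, so we use (3.1). The terms of $\bar\Theta-1$ act by $g\mapsto x\rhd g\lhd y$, with $x,y\in U^+$ and $|y|=\tau|x|\ne0$. They kill $c_\lambda$ and $g'_j$. They send $g_i$ to multiples of $c(\eta_{\varpi_i},e_{\tau i}\eta'_{\varpi_i})$. This is zero for $i\in J$, and restricts to zero in $\mathcal O_J$ for $i\notin J$.

Now use (5.1) with canonical bases. For $c_\lambda$, $g_j$ and $g'_j$ with $j\in J$, the only contributing pairs $(x,y)$ are $(1,1)$, $(1,e_j)$ and $(e_{\tau j},1)$ respectively. Each has coefficient $1$.

Let $i\notin J$ and $\eta=\eta_{\varpi_i}=\eta'_{\varpi_i}$. The pair $(1,e_i)$ contributes $\gamma_{\varpi_i}\diamond F_i$. In any other contributing pair, $x\eta$ lies in the simple $U_J$-module with lowest vector $e_i\eta$. This forces $y=1$, and $x\eta$ must be the highest canonical vector of that module. The coefficient is again $1$.

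This $x$ is the unique canonical basis element of weight $w_J\alpha_i$ outside $\sum_{j\in J}U^+e_j$. Its dual $c$ is therefore the unique element of $\mathbf D\cap X_J$ of that weight. By (D1), $\widetilde T_{w_J}(E_i)$ lies in $\mathbf C\cap X_J^+$, so it equals $c^+$. The contribution is thus $\gamma_{\varpi_i}\diamond G_i$. ∎

### 5.3. Proof of Theorems A(1) and B

**The embedding.** Let $\mathbb A\subset\mathbb H$ be the span of $\Gamma\,\xi(\mathcal O_J)$.

For $K_\mu K'_\nu\in\Gamma$ we have $\theta(\mu-\nu)=\nu-\mu$. By (5.1), all weights of $\xi(g)$ equal $-l(g)-\tau r(g)$ modulo $\theta$-fixed vectors. So conjugation by $\Gamma$ rescales $\xi(g)$ whenever $g$ is homogeneous for $l+\tau r$. Hence $\mathbb A$ is an algebra. By Lemma 5.2, it contains $\pi(\mathbb U^\imath)$.

Define the *class* of $a\otimes b$ to be
$$\big(r(b)-\theta l(a),\ r(a)\bmod P\big)\in\mathfrak h\times\mathfrak h/P.$$
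Because $\theta=-1$ on $\mathfrak h_J$, this is an algebra grading of $\mathbb H$. The map $\Lambda$ preserves it, and $\xi(\mathcal O_J)$ has class zero. The elements of $\Gamma$ of class zero are the quotients $\gamma_\lambda\gamma_{\lambda'}^{-1}$.

Since $\gamma_\lambda=\xi\langle c_\lambda\rangle$, every homogeneous element of $\mathbb A$ has the form $\gamma\,\xi(g)$. By Lemma 5.1, $\Lambda$ is injective on $\mathbb A$. But $\Lambda\pi:\mathbb U^\imath\to\mathbb P$ is bijective by (L). Therefore
$$\pi:\mathbb U^\imath\longrightarrow\mathbb A$$
is an isomorphism. Put $\Xi=\pi^{-1}\xi$. The remark after (5.1) now also shows that $\Lambda=\Lambda_J$ on $\mathbb U^\imath$.

**The bar involution.** The set $\mathcal S=\{g:\Xi(\psi g)=\overline{\Xi(g)}\}$ is a subalgebra that contains the elements of Lemma 5.2. Their images and $\Gamma$ generate $\mathbb A$.

Take the part of class zero and clear denominators. We find that for each $g$, some $\langle c_\lambda\rangle*g$ is a polynomial in those elements, and so lies in $\mathcal S$. Cancelling $\gamma_\lambda$ gives $g\in\mathcal S$. Thus $\Xi$ intertwines $\psi$ with bar.

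**Existence and uniqueness.** The element $\gamma\diamond\Xi(L_g)$ is bar invariant, and its image under $\Lambda$ is $\equiv\gamma\diamond\beta(g)$. By Lemma 5.1, this provides $C_b$ for every $b$.

Suppose that $u\in\mathbb U^\imath$ is bar invariant and $\Lambda u\equiv0$. By (L), its lowest component is a bar invariant element of $\mathfrak m\mathbf C$. So $u=0$, which proves uniqueness.

By the same argument, the lowest component of $\Lambda C_b$ is exactly $b$. Heights in $\mathbb P$ are at most $0$. Hence $\{\Lambda C_b\}$ is a basis of $\mathbb P$, equivalent to $\mathbf C\cap\mathbb P$. So $\mathbf C^\imath=\Gamma\diamond\Xi(\mathbf L_J)$ is a basis of $\mathbb U^\imath$.

**Structure constants.** For some $s\in\mathbb Q$,
$$(\gamma\diamond\Xi L_g)(\gamma'\diamond\Xi L_{g'})=v^s\,(\gamma\gamma')\diamond\Xi(L_g*L_{g'}).\tag{5.2}$$
So the structure constants lie in $\mathcal A$.

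For $J=\emptyset$, the map $\Xi$ is the realization of [I], up to the rescaling in §2.4. Proposition 3.1 is then the construction of [II, Theorem B]. ∎

**Remark 5.3.** Uniqueness has two further consequences.

(a) If $I'\supset J$ is $\tau$-stable, the basis for $(I',J,\tau)$ is a subset of the basis for $(I,J,\tau)$.

(b) Grade the ring $\mathbb U$ by the exponent of $v$ modulo $\frac12\mathbb Z$, and by the Cartan exponents modulo the root lattice. The degree zero parts of $\mathbb U$ and $\mathbb U^\imath$ are $\widetilde{\mathbf U}$ and $\widetilde{\mathbf U}^\imath$. Projection to degree zero commutes with bar and $\Lambda$, and preserves $\mathfrak m\mathbf C$. So the $C_b$ with $b\in\widetilde{\mathbf U}$ lie in $\widetilde{\mathbf U}^\imath$. By triangularity they form a basis of it.

## 6. Positivity

*Proof of Theorem A(3).* First suppose that $\tau=\tau_I$. For the diagram $(I,I,\tau_I)$ we have $\mathbb U^\imath=\mathbb U$, $\Lambda=\mathrm{id}$ and $\mathbf C^\imath=\mathbf C$. So Theorem B embeds $(\mathcal O,*)$ in $\mathbb U$, taking $\{L_g\}$ into $\mathbf C$.

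By (D2), the structure constants of $\{L_g\}$ have nonnegative coefficients. By Proposition 3.1, the same holds for $\mathbf L_J$. By (5.2), it holds for $\mathbf C^\imath$.

For general $\tau$, uniqueness reduces us to irreducible Satake diagrams. The diagonal type is (D2). Every other simply-laced irreducible diagram with $\tau\ne\tau_I$ arises by deleting white nodes from a diagram with $\tau=\tau_I$. In terms of real forms, the full list is:

| Diagram with $\tau\ne\tau_I$ | Larger diagram with $\tau=\tau_I$ |
|---|---|
| AI: $\mathfrak{sl}_n(\mathbb R)$ | $\mathfrak{so}(2m,2m)$, with $2m\ge n$ |
| AII: $\mathfrak{su}^*(2n)$ | DIII: $\mathfrak{so}^*(4n)$ |
| $\mathfrak{so}(p,q)$, with $p,q$ odd | $\mathfrak{so}(p+1,q+1)$ |
| EI | EV |
| EIV | EVII |

Remark 5.3(a) finishes the proof. ∎

## 7. Symmetries

We prove Theorem A(2). Let $M\supset J$ be $\tau$-stable, and use the notation of §5.1. In this section, the height of an element means $\mathrm{ht}_M$ of its weight.

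By the commutation relations, each $\mathbb U(p,d,q)$ is a bimodule over the algebra $\mathbb U(0,0,0)$. It is therefore stable under $\widetilde T_m^{\pm1}$ for $m\in M$, as one sees from their values on generators. So $\Lambda_M$ is a $\mathbb U(0,0,0)$-bimodule map that commutes with these operators.

### 7.1. A grading and a factorization

For $x\in X_M$ and $a,b\in\mathbb B_M$ define
$$x\star(a\otimes b)=v^{(|x|,\deg(a\otimes b))/2}\,a\otimes xb .$$
Since $x$ is invariant under $\mathbb B_M\rhd$, formula (2.4) gives, for any Cartan monomial $\gamma$,
$$x\star(a^+\gamma\,b^-)=v^{(|x|,\deg(a^+b^-))/2}\,a^+(\gamma\diamond x^-)\,b^-.\tag{7.1}$$
In particular $\Lambda(x\star u)=x\star\Lambda u$.

**Lemma 7.1.** *Put $\mathbb U^\imath[n]=\mathbb U^\imath\cap\mathbb U[n]$.*

1. *We have $\mathbb U^\imath=\bigoplus_{n\ge0}\mathbb U^\imath[n]$. All components of $u\in\mathbb U^\imath[n]$ have height at least $-n$, and $\Lambda_Mu$ is the component of height $-n$.*
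2. *The space $\Lambda_M(\mathbb U^\imath)$ is contained in the span of $X_M\star\mathbb U^\imath[0]$.*

*Proof.* By (2.5) and the coideal property, $\mathbb U^\imath$ is stable under the operators
$$a\otimes b\mapsto(x\rhd a)\otimes(b\lhd y)\qquad(x,y\in\mathbb B).$$
They commute with the map $\pi$ of §5, and send $\xi(g)$ to $\xi(\tau x\rhd g\lhd y)$. So they send $\Xi(g)$ to $\Xi(\tau x\rhd g\lhd y)$. With $\chi(g)=\Xi(g)(1\otimes1)$, this says that
$$\Xi(g)=\sum\chi(g_{(2)})\,\tau\ell(g_{(3)})\otimes\ell(g_{(1)}).\tag{7.2}$$

Thus $\Xi(g)\in\mathbb U[n]$ for $n=\mathrm{ht}_M(l(g)-r(g))$. A component of type $(p,d,q)$ has height $p-q=2p+d-n$, and $p,d\ge0$. This proves (1).

Let $g\mapsto g^0$ denote the Hopf projection of $\mathcal O_J$, or of $\mathbb B$, onto the part where $\mathrm{ht}_M(l-r)=0$. Put $\mathsf p(b)=\sum b_{(1)}\mathsf s(b_{(2)}^0)$. Then $\mathsf p(b)\in X_M$ and $b=\sum\mathsf p(b_{(1)})b_{(2)}^0$. By (7.2),
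$$\Lambda_M\Xi(g)=\sum\chi(g_{(3)}^0)\,\tau\ell(g_{(4)}^0)\otimes\mathsf p(\ell g_{(1)})\,\ell(g_{(2)}^0).$$
Up to a power of $v$ in each term, this is $\sum\mathsf p(\ell g_{(1)})\star\Xi(g_{(2)}^0)$. The span in (2) is stable under $\Gamma$, so (2) follows. ∎

### 7.2. The anti-involution and the black operators

**Lemma 7.2.** *The map $\sigma^\imath$ extends to an anti-automorphism $\phi$ of $\mathbb U$ that commutes with bar, permutes $\mathbf C$, and maps $\mathbb U(p,d,q)$ to $\mathbb U(q,d,p)$.*

*Proof.* Put $\phi_0=\widetilde T_{w_J}\tau\sigma\omega$. For $u$ of weight $\alpha$ and degree $\delta$, let $\zeta$ be the orthogonal projection of $\alpha+\delta$ to $\mathfrak h_J$. Set
$$\phi(u)=(K'_{-\alpha}K_\zeta K'_\zeta)\diamond\phi_0(u).$$
The element $K_\zeta K'_\zeta$ is central, $\phi_0(u)$ has weight $-\theta\alpha$, and $(\alpha,\theta\alpha')$ is symmetric in $\alpha,\alpha'$. Hence $\phi$ is an anti-automorphism. It commutes with bar, and it permutes $\mathbf C$ by (D1).

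The map $\phi_0$ changes the type $(p,d,q)$ to $(q,d+p-q,p)$. The factor $K'_{-\alpha}$ then adds $q-p$ to the middle entry.

For $j\in J$ and $i\notin J$, the map $\phi_0$ acts by
$$E_j\mapsto K_j^{-1}\diamond E_j,\quad F_j\mapsto K_j'^{-1}\diamond F_j,\quad F_i\mapsto\widetilde T_{w_J}(E_{\tau i}),\quad G_i\mapsto K'_{\theta\alpha_i}\diamond F_i.$$
So $\phi$ fixes $E_j,F_j$ and exchanges $F_i,G_i$. On $\Gamma$ it sends $K_\mu K'_\nu$ to $K_\nu K'_\mu$. Thus it extends $\sigma^\imath$. ∎

In particular, $\sigma^\imath$ preserves $\mathbb U^\imath[n]$. For $u\in\mathbb U^\imath[n]$, take the component of height $-n$ in $\sigma^\imath(u)\Upsilon=\Upsilon\sigma(u)$. By linearity we get, for all $u\in\mathbb U^\imath$,
$$\Lambda_M(\sigma^\imath u)\,\Upsilon_M=\Upsilon_M\,\sigma(\Lambda_Mu).\tag{7.3}$$

Taking $M=J$ gives $\Lambda\sigma^\imath=\sigma\Lambda$ on $\mathbb U^\imath$. We also have $\Lambda\widetilde T_j=\widetilde T_j\Lambda$ on $\mathbb U^\imath$ for $j\in J$. By (D1) and uniqueness,
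$$\sigma^\imath(C_b)=C_{\sigma b},\qquad\widetilde T_j(C_b)=C_{\widetilde T_jb}.$$

### 7.3. The relative braid operators

Let $i\notin J$ and $M=J\cup\{i,\tau i\}$. Define anti-automorphisms of $\mathbb U^\imath$ and of $\mathbb U$, respectively, by
$$\mathbf S=\widetilde T_{w_J}\sigma^\imath\mathbf T_i^{-1},\qquad S=\widetilde T_{w_M}\sigma .$$
It remains to show that $\mathbf S$ permutes $\mathbf C^\imath$.

Apply $\Lambda_M$ to (I3) and compare with (7.3). This gives $\sigma\Lambda_M\sigma^\imath\mathbf T_i^{-1}=\widetilde T_{r_i}^{-1}\Lambda_M$, that is,
$$\Lambda_M\mathbf S=S\Lambda_M .\tag{7.4}$$
The map $\Lambda_M$ is injective on $\mathbb U^\imath$, and $S$ preserves height. So $\mathbf S$ preserves each $\mathbb U^\imath[n]$, and it equals $S$ on $\mathbb U^\imath[0]$.

**Step 1: $\mathbf S$ commutes with bar.** The spaces $\mathbb U(p,d,q)$ with $pq=0$ are bar stable. Hence $\mathbb U^\imath[0]$ and $\mathbb U^\imath[1]$ are bar stable, and $\Lambda_M$ commutes with bar on them. They generate $\mathbb U^\imath$, so the claim follows from (7.4).

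**Step 2: $S$ permutes $\mathbf C^\imath\cap\mathbb U^\imath[0]$.** Put $\mathbb P_M=\mathbb U_J^+\Gamma\,\mathbb U_M^-=\Lambda(\mathbb U^\imath[0])$. By Remark 5.3(a) and $\Gamma$-equivariance, the $C_b$ with $b\in\mathbb P_M$ form a basis of $\mathbb U^\imath[0]$.

The automorphism $\Phi=\widetilde T_{w_J}S\phi$ preserves $\mathbb U^\imath[0]$, commutes with bar and permutes $\mathbf C$. Since $\widetilde T_{w_J}$ commutes with $\widetilde T_{w_M}$, we have $\widetilde T_{w_J}S\phi_0=\widetilde T_{w_M}\tau\omega$.

So for $m\in M$, the map $\Phi$ sends $E_m$ and $F_m$ to Cartan multiples of $E_{\tau_M\tau m}$ and $F_{\tau_M\tau m}$. It therefore permutes the spaces $(\mathbb U^+_M)_\alpha\,\gamma\,(\mathbb U^-_M)_{-\alpha'}$ and preserves $\mathrm{ht}_J$ on them.

The algebra $\mathbb P_M$ is the span of the $\mathrm{ht}_J$-lowest components of elements of $\mathbb U^\imath[0]$. Hence $\Phi(\mathbb P_M)=\mathbb P_M$, and $\Phi$ commutes with $\Lambda$ on $\mathbb U^\imath[0]$. By uniqueness, $\Phi(C_b)=C_{\Phi b}$ for $b\in\mathbb P_M$. Together with §7.2, this proves the claim.

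**Step 3: $S$ respects $\star$.** The map $S$ is an involution and $X_M^-=\mathbb U^-\cap S(\mathbb U^-)$. So $S$ preserves $X_M^-$. Write $S(x^-)=(Sx)^-$. By (D1), $S$ permutes $\mathbf D\cap X_M$.

Next, $S$ reverses products, maps $\mathbb U_M^\pm$ into $\mathbb B_M^\mp$, and acts on weights and degrees by $w_M$. Applying it to (7.1) with $a,b\in\mathbf f\cap\mathbb B_M$ gives
$$S(x\star u)=Sx\star Su .$$
Thus $S$ permutes the elements $x\star C_b$, for $x\in\mathbf D\cap X_M$ and $b\in\mathbf C\cap\mathbb P_M$.

**Step 4: conclusion.** For weight elements $a,a'\in\mathbb B_M$ we have
$$x\star\langle a\otimes a'\rangle=\big\langle a\otimes v^{(|x|,l(a'))/2}xa'\big\rangle .$$
By Lemma 2.1, the elements $\Lambda(x\star C_b)=x\star\Lambda C_b$ therefore form a basis of $\mathbb P$ equivalent to $\mathbf C\cap\mathbb P$.

Let $C\in\mathbf C^\imath$. By Lemma 7.1, we can write $\Lambda_MC=\sum k_{x,b}\,x\star C_b$. Applying $\Lambda$ shows that one coefficient lies in $1+\mathfrak m$ and all the others lie in $\mathfrak m$.

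By (7.4) and Step 3, the same holds for $\Lambda_M\mathbf SC$. So $\Lambda\mathbf SC$ is congruent to an element of $\mathbf C\cap\mathbb P$. By Step 1 and uniqueness, $\mathbf SC\in\mathbf C^\imath$. This proves Theorem A(2). ∎

## 8. Casimir elements

*Proof of Theorem C.* Take $J=I$ and $\tau=\tau_I$. Then $\mathbb H=\mathbb U$ and $\Xi=\xi$. Define $z\in\mathcal O$ by $z(u)=\mathrm{tr}_V(tu)$, and put $\epsilon=(-1)^{\langle2\rho^\vee,\lambda\rangle}$.

**The element $\xi(z)$ is central.** By (4.1), $t^2$ is central. Write $t_1=t\otimes1$. Then (4.2) gives $t_1\Omega^\tau=R^{-1}t_1$ and $\Omega^\tau t_1=t_1R^{-1}$. By (2.1) and cyclicity of the trace,
$$(z*g)(u)=(\mathrm{tr}_V\otimes g)\big(\Delta(u)R^{-1}t_1\big)=(\mathrm{tr}_V\otimes g)\big(t_1R^{-1}\Delta^{op}(u)\big)=(g*z)(u).$$
So $\xi(z)$ commutes with $\xi(\mathcal O)$. It has weight zero, so it also commutes with $\Gamma$.

**It equals $\epsilon Z_V$.** Write $R=\sum R'\otimes R''$. By (2.4), the coefficient of $K_{-\nu}K'_\nu$ in the Cartan term of $\xi(z)$ is $z(1_\nu k)$, where
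$$k=\sum\mathsf s^{-1}(\Omega'')\,t\,\tau(\Omega')=\Big(\sum\mathsf s^{-1}(R'')\,\mathsf s(R')\Big)\,t.$$
No other Cartan monomials occur.

The factor in parentheses is the inverse of Drinfeld's element, so it acts on $V$ as a multiple of $h_{2\rho}$. On the lowest vector it acts by $v^{(\lambda,\lambda)}$. Hence it acts on $V$ as $v^{(\lambda,\lambda+2\rho)}h_{2\rho}$.

The rank one formula in Lemma 4.1, applied to extremal vectors, shows that $t^2$ acts on $V$ by $\epsilon\,v^{-(\lambda,\lambda+2\rho)}$. Therefore $z(1_\nu k)=\epsilon\,v^{(2\rho,\nu)}\dim V_\nu$, as required.

**It is bar invariant.** Consider a finite-dimensional simple $\mathbb U$-module of highest weight $\zeta$. On the lowest vector, $Z_V$ acts by $\sum_\nu\dim V_\nu\,v^{(\nu,\,2\rho-2w_I\zeta)}$. On the highest vector, $\overline{Z_V}$ acts by $\sum_\nu\dim V_\nu\,v^{-(\nu,\,2\rho+2\zeta)}$. These scalars agree, by the substitution $\nu\mapsto w_I\nu$. Such modules separate the elements of $\mathbb U$, so $\overline{Z_V}=Z_V$.

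**It is congruent to a basis element.** We have $z=\langle z'\rangle$ with $z'(u)=\mathrm{tr}_V(Tu)$. By (5.1),
$$\xi(z)=\sum_{\mathbf a,\mathbf a',\nu}\mathrm{tr}_V\big(Te^{\mathbf a'}\,Te^{\mathbf a}1_\nu\big)\,\big\langle\tau D_{\mathbf a,\nu}\otimes D_{\mathbf a',\nu'}\big\rangle .$$
Compute the traces in the upper global basis of $V$, and let $x_0$ be its lowest element. By Lemma 4.1, each $Te^{\mathbf a}$ sends every basis vector to $x_0$ or to $0$, modulo $\mathfrak m$.

So the trace lies in $1+\mathfrak m$ if $\mathbf a=\mathbf a'=\mathbf a(x_0)$ and $\nu=w_I\lambda$. In all other cases it lies in $\mathfrak m$.

Thus $\epsilon Z_V$ is bar invariant and congruent to an element of $\mathbf C$. It therefore equals that element. ∎
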